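\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\CP{\mathbb{CP}}
\newcommand{\mass}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Eguchi-Hanson Solitons and\\ Hermitian Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Clarkson and Mann conjectured that the Eguchi-Hanson-AdS soliton has the least mass in its asymptotic class. We prove this, with rigidity, for Hermitian metrics. No symmetry or smallness is assumed, and the argument works in every even dimension $\geq 4$. As a consequence, we settle Dold's conjecture that the soliton minimizes the mass among $\mathbf{U}(2)$-invariant initial data with arbitrary second fundamental form. We also show that it is the only static solution in this symmetry class, as predicted by Dafermos and Holzegel.
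\end{abstract}

Let $(M^n,h)$ be a complete Riemannian manifold whose scalar curvature satisfies
\begin{equation}\label{scal}
s\geq -n(n-1).
\end{equation}
In general relativity, this inequality holds on any maximal slice of a space-time which obeys the dominant energy condition with a suitably normalized negative cosmological constant. When $M$ is asymptotic to hyperbolic space $\mathbb{H}^n$, it has a {\em mass}, which is non-negative if, for example, $M$ is spin \cite{ch,wang}. But if the end of $M$ is modeled on a quotient of $\mathbb{H}^n$, the mass can be negative.

The basic examples are due to Clarkson and Mann \cite{cm1,cm2}. Let $n=2m\geq 4$, let $p>m$ be an integer, and let $\ZZ_p$ act on $\CC^m$ by scalar multiplication. Write the round metric on $S^{n-1}/\ZZ_p$ as $\sigma^2+g_{FS}$, where $\sigma$ is the standard contact form and $g_{FS}$ is the Fubini-Study metric on $\CP_{m-1}$. The {\em Eguchi-Hanson soliton} is then
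\begin{equation}\label{soliton}
h_0=\frac{dr^2}{(1+r^2)f}+r^2\left(f\sigma^2+g_{FS}\right),\qquad f=1-\frac{a^n}{r^n},\qquad a^2=\frac{p^2}{m^2}-1,
\end{equation}
where $r\geq a$. This is a smooth complete metric on the unit disk bundle $X$ in $\mathcal{O}(-p)\to\CP_{m-1}$. It is a slice of the static vacuum space-time $-(1+r^2)dT^2+h_0$, and its mass is
$$\mass(h_0)=-\frac{a^n}{2(n-1)}.$$

For $n=4$, Clarkson and Mann conjectured that every other metric with $s=-12$ and the same asymptotics has larger mass \cite[Conjecture 3]{cm2}. This is the lens-space counterpart of the Horowitz-Myers conjecture \cite{hm} for toroidal ends, which was proved by Brendle and Hung \cite{bh}. Their proof slices the manifold by hypersurfaces dual to classes in the first cohomology of the torus, and a lens space has no such classes. To our knowledge, the evidence for the Clarkson-Mann conjecture has so far been perturbative. It consists of a second-variation analysis \cite{cm1,cm2}, and a theorem of Dafermos and Holzegel \cite{dh} on small $\mathbf{U}(2)$-invariant perturbations; see also \cite{cz,dold,dhkm}.

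However, the soliton has another feature: it is {\em Hermitian} with respect to the usual complex structure of $X$. Does it at least minimize the mass among Hermitian metrics? We will see that it does, even if the topology of the interior is allowed to change. Our fall-off conditions are spelled out in Definition \ref{adm} below.

\begin{main}\label{A}
Let $m=2$ and $p\geq 3$. Let $M$ be a connected complex surface which coincides with $X$ outside a compact set, and let $h$ be a Hermitian metric on $M$ which is asymptotic to $h_0$ and has $s\geq -12$. Then
$$\mass(h)\geq-\frac{(p^2-4)^2}{96}.$$
If equality holds, then $(M,h)$ is biholomorphically isometric to $(X,h_0)$.
\end{main}

This is a large class of competitors. Any Hermitian metric which equals $h_0$ near infinity, however wild it is elsewhere, can be conformally rescaled so as to satisfy these hypotheses with $s=-12$; see \cite{acf}. Moreover, the phenomenon is not special to dimension four:

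\begin{main}\label{B}
Let $m\geq 2$ and $p>m$. Let $M$ be $X$, or any connected complex manifold with a proper holomorphic map to $X$ which is biholomorphic over the complement of a compact set. If $h$ is a Hermitian metric on $M$ which is asymptotic to $h_0$ and satisfies \eqref{scal}, then $\mass(h)\geq\mass(h_0)$. If equality holds, then $(M,h)$ is biholomorphically isometric to $(X,h_0)$.
\end{main}

We stress that the integrability of the complex structure is essential to our proof. We do {\em not} prove the Clarkson-Mann conjecture for arbitrary Riemannian metrics.

On the other hand, $\mathbf{U}(2)$-invariant metrics are automatically Hermitian. This symmetry class, also called {\em biaxial Bianchi IX}, is the one in which the dynamics near the soliton has been studied \cite{dh,dold}. Dold \cite[Conjecture 1.13]{dold} conjectured that the soliton minimizes the mass among all vacuum initial data of this type, time-symmetric or not. Our Hermitian inequality implies that this is true, even in the presence of matter:

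\begin{main}\label{C}
Let $m=2$ and $p\geq 3$, and let $(h,K)$ be smooth, $\mathbf{U}(2)$-invariant, asymptotically locally AdS initial data on $X$ which satisfy the dominant energy condition. Then their mass is at least $-(p^2-4)^2/96$. Equality holds if and only if the data are induced on a $\mathbf{U}(2)$-invariant space-like hypersurface of the soliton space-time.
\end{main}

Dafermos and Holzegel also conjectured that no globally regular static solution has mass strictly between $\mass(h_0)$ and $0$; see \cite{dh} and \cite[\S 1.4]{dold}. In the symmetry class they considered, there are in fact no other static solutions of any mass:

\begin{main}\label{D}
Let $m=2$ and $p\geq 3$. Suppose that $h$ and $N>0$ are a smooth $\mathbf{U}(2)$-invariant metric and function on $X$, and that $-N^2dT^2+h$ is an asymptotically locally AdS Einstein metric with Einstein constant $-4$. Then, after a constant rescaling of $T$, this is the soliton space-time.
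\end{main}

Theorems \ref{A} and \ref{B} are proved by multiplying \eqref{scal} by an explicit positive function, built from the volume form of $h$, and then integrating by parts. The idea of integrating the scalar curvature against a weight adapted to special coordinates goes back to Brill \cite{brill}, and was applied to symmetric cases of the Horowitz-Myers conjecture in \cite{bchmn}. Complex geometry has previously been used to compute the mass of asymptotically locally Euclidean manifolds, by Hein and LeBrun \cite{hl} in the K\"ahler case and recently in \cite{herm} in the Hermitian case.

\section{Generalities}

Let $(M,J,h)$ be a Hermitian manifold of real dimension $n=2m$, with associated $2$-form $\omega=h(J\cdot,\cdot)$. Its {\em Lee form} $\theta$ is defined by $d\omega^{m-1}=\theta\wedge\omega^{m-1}$. We let $\Lambda$ denote the trace of a $2$-form with respect to $\omega$, so that $\Lambda\omega=m$, and we set $d^cF=-dF\circ J$ and $\Delta=\dv\nabla$. Then
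\begin{equation}\label{box}
\Lambda(dF\wedge d^cF)=|dF|^2,\qquad \square F:=\Lambda\,dd^cF=\Delta F-\langle\theta,dF\rangle .
\end{equation}
In local holomorphic coordinates, write the volume form of $h$ as $e^V$ times the Euclidean one. The function $-\square V$ is independent of the coordinates, and is the Chern scalar curvature. We will need Gauduchon's formula \cite{gaud} relating it to $s$.

\begin{lem}\label{gauduchon}
Any Hermitian metric satisfies
$$s=-\square V-\dv\theta-\tfrac12|d\omega|^2\ \leq\ -\square V-\dv\theta-\frac{|\theta|^2}{n-2},$$
with equality if $h$ is conformally K\"ahler.
\end{lem}

\begin{proof}
Since conventions vary, we check the constants. For a Hermitian variation $e$ of the flat metric, $\dot V=\frac12\tr e$ and $\dot\theta=\frac12d\tr e-\dv e$, while $\dot s=\dv\dv e-\Delta\tr e$. Thus $s+\square V+\dv\theta$ involves no second derivatives of $h$. It is therefore a $\mathbf{U}(m)$-invariant quadratic form in $d\omega$, and so is a combination of the squared norms of the trace part and the primitive part of $d\omega$.

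For $h=e^{2\varphi}h_{\rm Euc}$ we have $V=n\varphi$ and $\theta=(n-2)d\varphi$, so that
$$s+\square V+\dv\theta=-(n-2)|d\varphi|^2=-\tfrac12|d\omega|^2.$$
This fixes the first coefficient. The primitive part only occurs when $m\geq 3$, and its coefficient is fixed by the product of the Iwasawa manifold with $\CC^{m-3}$, where $\square V=0$, $\theta=0$, $|d\omega|^2=4$, and $s=-2$.

Finally, the trace part of $d\omega$ is $\theta\wedge\omega/(m-1)$, which has squared norm $|\theta|^2/(m-1)$, and the primitive part vanishes if $h$ is conformally K\"ahler.
\end{proof}

We next describe the soliton in these terms. View $X$ as the blow-up at the origin of $\{|z|<1\}/\ZZ_p$, and set $\rho=\log|z|$. Then $\sigma=d^c\rho$ and $d\sigma=2\omega_{FS}$. The function $r$ is defined on $X$ by
$$\rho=-\int_r^\infty\frac{dr}{urf},\qquad\mbox{where}\quad u:=\sqrt{1+r^2}.$$
Now \eqref{soliton} becomes the Hermitian metric $r^2f(d\rho^2+\sigma^2)+r^2g_{FS}$, with associated $2$-form
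$$\omega_0=\omega_1+\omega_2,\qquad\omega_1=r^2f\,d\rho\wedge\sigma,\qquad\omega_2=r^2\omega_{FS}.$$
Since $u=p/m$ at $r=a$, the squared fiber norm $|z|^{2p}$ of $\mathcal{O}(-p)$ is $r-a$ times a smooth positive function of $r$. It follows that $r$, $\omega_1$, and $\omega_2$ are smooth across the zero section, and that $\omega_0$ is positive there. The $(1,1)$-forms $\omega_1$ and $\omega_2$ are semi-positive, of ranks $1$ and $m-1$.

It will be convenient to set
$$w=u+1,\qquad\varepsilon=\frac2w .$$
Because $u\geq p/m\geq 1+1/m$, we have
\begin{equation}\label{eps}
0<\varepsilon\leq\frac{n}{n+1}.
\end{equation}

\begin{lem}\label{model}
The metric $w^{-2}h_0$ is K\"ahler, so that $h_0$ has Lee form $(n-2)du/w$. Moreover, if $e^{V_0}$ is the local volume density of $h_0$, then
\begin{align*}
du\wedge d^cu&=r^2f\,\omega_1,\\
dd^cu&=u\,[2f+n(1-f)]\,\omega_1+2f\,\omega_2,\\
dd^cV_0&=n\,\omega_1+n\varepsilon\,\omega_2 .
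\end{align*}
\end{lem}

\begin{proof}
We have $du=r^2f\,d\rho$ and $d(r^2f)/du=u[2f+n(1-f)]$, which gives the first two formulas. Since $r^2=(u-1)w$, we also have $w^{-2}\omega_0=\frac12d\left(\frac{u-1}{w}\sigma\right)$. Finally, in the coordinates $z$,
$$V_0=\log(r^n-a^n)-n\rho,$$
so that $d^cV_0=n(u-1)\sigma$. Applying $d$ gives the last formula.
\end{proof}

We can now specify the metrics to which our results apply.

\begin{defn}\label{adm}
A connected complex manifold $M$ {\em coincides with $X$ outside a compact set} if the complement of a compact set $C\subset M$ is biholomorphically identified with $\{r>R_0\}\subset X$, in such a way that $M_R:=C\cup\{R_0<r\leq R\}$ is compact for each $R>R_0$. A smooth metric $h$ on $M$ is then {\em asymptotic to $h_0$} if
\begin{equation}\label{decay}
|h-h_0|=o(r^{-m}),\qquad|\nabla(h-h_0)|=O(r^{-m}),
\end{equation}
where the norm and connection are those of $h_0$.
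\end{defn}

For comparison, Clarkson and Mann require $|h-h_0|=O(r^{-4})$ when $m=2$.

Given a background metric $g$ and a symmetric tensor $e$, set
$$\mathbb{U}_g(e)=u\,(\dv e-d\tr e)-e(\nabla u,\cdot)+(\tr e)\,du,$$
with all operations defined by $g$. Let $h_*$ be the hyperbolic metric obtained by setting $f\equiv1$ in \eqref{soliton}. The {\em mass} \cite{ch,wang} of $h$ is then
$$\mass(h)=c_{n,p}\lim_{R\to\infty}\int_{r=R}\star_{h_*}\mathbb{U}_{h_*}(h-h_*),\qquad c_{n,p}=\frac{p}{2(n-1)|S^{n-1}|}.$$
For $h=h_0$, the normal component of the integrand is asymptotic to $-a^nr^{1-n}$, which gives the value of $\mass(h_0)$ quoted above. Since $h_0-h_*$ and its derivative are $O(r^{-n})$, condition \eqref{decay} allows us to change backgrounds, and so obtain
\begin{equation}\label{relative}
\mass(h)-\mass(h_0)=c_{n,p}\lim_{R\to\infty}\int_{r=R}\star_{h_0}\mathbb{U}_{h_0}(h-h_0).
\end{equation}
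For the metrics of Theorems \ref{A} and \ref{B}, our proof will show that this limit exists in $\RR\cup\{+\infty\}$.

In complex dimension two, the map to $X$ required by Theorem \ref{B} always exists:

\begin{prop}\label{surface}
If $m=2$ and $M$ coincides with $X$ outside a compact set, then the identification extends to a proper holomorphic map $\pi:M\to X$ which is biholomorphic over $\{r>R_0\}$.
\end{prop}

\begin{proof}
The monomials of degree $p$ embed $\CC^2/\ZZ_p$ in $\CC^{p+1}$. Since each $M_R$ has connected, strictly pseudoconvex boundary, these functions extend holomorphically from the end to all of $M$, by the Kohn-Rossi theorem \cite{kr}. The relations between them persist by analytic continuation, so we obtain a holomorphic map $M\to\CC^2/\ZZ_p$.

By the maximum principle, the image of $C$ misses $\{r>R_0\}$, and lies in $\{|z|<1\}/\ZZ_p$. Our map is therefore a proper map of degree one from a smooth surface onto the normal surface $\{|z|<1\}/\ZZ_p$. Any such map factors through the minimal resolution \cite[\S III.6]{bpv}, which in our case is $X$.
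\end{proof}

\section{A Pointwise Inequality}\label{pointwise}

Throughout this section, $\pi:M\to X$ is a holomorphic map as in Theorem \ref{B}, and $h$ is an {\em arbitrary} Hermitian metric on $M$. Functions and forms on $X$ will be pulled back to $M$ without comment, while all norms, traces, and divergences are those of $h$. We compare $h$ with $h_0$ by means of the non-negative functions $v$, $x$, and $y$ defined by
$$\omega_0^m=v^m\omega^m,\qquad x=\Lambda\omega_1,\qquad(m-1)\,y=\Lambda\omega_2 .$$
All three equal $1$ when $h=h_0$. Notice that $v$ vanishes exactly on the critical set of $\pi$, which has measure zero. Off this set, we put $\ell=m\log v$.

If $c_1,c_2\geq0$, the form $c_1\omega_1+c_2\omega_2$ is semi-positive, and has $m^{\rm th}$ power $c_1c_2^{m-1}\omega_0^m$. The arithmetic-geometric mean inequality for its eigenvalues thus says that
\begin{equation}\label{amgm}
c_1x+(m-1)c_2\,y\ \geq\ m\,c_1^{1/m}c_2^{1-1/m}\,v .
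\end{equation}
Next, set $\zeta=du/w$. Lemma \ref{model} tells us that
\begin{equation}\label{du}
|\zeta|^2=f(1-\varepsilon)x,\qquad\square u=u\,[2f+n(1-f)]\,x+(n-2)fy .
\end{equation}
Since $V=V_0-\ell$ up to a pluriharmonic function, Lemmas \ref{gauduchon} and \ref{model} also yield
\begin{equation}\label{upper}
s\ \leq\ \Delta\ell-\langle\theta,d\ell\rangle-\dv\theta-\frac{|\theta|^2}{n-2}-n\,[x+(m-1)\varepsilon y].
\end{equation}

We now introduce a weight $A$ and an auxiliary function $Q$ by
\begin{equation}\label{weight}
(A,Q)=\begin{cases}
\left(wv^m-v^{m-1},\ \ v^m-\varepsilon v^{m-1}\right)&\mbox{where }v\geq\varepsilon,\\[4pt]
\left(\frac14w^2v^{m+1},\ \ 0\right)&\mbox{where }v\leq\varepsilon,
\end{cases}
\end{equation}
and consider the $1$-form
$$Y=A\,(\theta-d\ell)+Q\,du .$$
Both cases of \eqref{weight} give $(v^{m-1},0)$ when $v=\varepsilon$. The weight $A$ is positive wherever $v$ is, and reduces to the static potential $u$ when $v=1$.

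Near the critical set of $\pi$,
$$Y=\frac{w^2}{4}\left(v^{m+1}\theta-\frac{m}{m+1}\,dv^{m+1}\right).$$
Here $v^{m+1}$ is locally a smooth positive multiple of $|\det d\pi|^{2+2/m}$, where $\det d\pi$ is the holomorphic Jacobian, and so is of class $C^2$. Thus $Y$ is locally Lipschitz on all of $M$. Almost everywhere on each of the two regions in \eqref{weight}, its derivative may be computed from the corresponding formula.

\begin{lem}\label{first}
Almost everywhere on $M$,
$$A\,[s+n(n-1)]+\dv Y\ \leq\ (1-f)E_0+fE_1,$$
where, for $v\geq\varepsilon$,
\begin{align*}
E_0&=n(n-1)A-nv^{m-1}\left[(v+1-\varepsilon)\,x+(m-1)(2v-\varepsilon)\,y\right],\\
E_1&=n(n-1)A-2v^{m-1}\left[(n-1)v-(m-1)\varepsilon\right]\left[x+(m-1)y\right],
\end{align*}
and, for $v\leq\varepsilon$,
\begin{align*}
E_0&=nA\left[n-1-x-(m-1)\varepsilon y\right],\\
E_1&=nA\left[n-1-\varepsilon x-(m-1)\varepsilon y\right].
\end{align*}
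Equality holds identically when $h=h_0$.
\end{lem}

\begin{proof}
Regard $A$ and $Q$ as functions of $(w,\ell)$, and denote partial derivatives by subscripts. When we add $\dv Y$ to $A$ times \eqref{upper}, the terms $\Delta\ell$ and $\dv\theta$ cancel. Using \eqref{box}, we are left with
\begin{equation}\label{sum}
As+\dv Y\ \leq\ \Gamma+Q\,\square u-nA\,[x+(m-1)\varepsilon y],
\end{equation}
where
\begin{align*}
\Gamma={}&-A_\ell|d\ell|^2+(A_\ell-A)\langle\theta,d\ell\rangle-\frac{A}{n-2}|\theta|^2\\
&+(A_w+Q)\langle\theta,du\rangle+(Q_\ell-A_w)\langle d\ell,du\rangle+Q_w|du|^2 .
\end{align*}
Write $\theta=\vartheta+(n-2)\zeta$, and observe that
\begin{equation}\label{young}
\frac1m|\vartheta|\,|d\ell|\ \leq\ |d\ell|^2+\frac{|\vartheta|^2}{n-2}.
\end{equation}

First suppose that $v\geq\varepsilon$. Then
$$A_\ell-A=\frac{v^{m-1}}{m},\quad A_w+Q=\frac{2A}{w},\quad Q_\ell-A_w=-\frac{(n-2)v^{m-1}}{mw},\quad Q_w=\frac{2v^{m-1}}{w^2},$$
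and therefore
$$\Gamma=-A_\ell|d\ell|^2+\frac{v^{m-1}}{m}\langle\vartheta,d\ell\rangle-\frac{A}{n-2}|\vartheta|^2+\left[(n-2)A+2v^{m-1}\right]|\zeta|^2 .$$
Since $A_\ell\geq A\geq v^{m-1}$ in this region, the first three terms have non-positive sum by \eqref{young}. After discarding them and substituting \eqref{du}, the right-hand side of \eqref{sum} becomes an affine function of $f$, whose coefficients are
$$\begin{array}{c|c|c}
&x&(m-1)y\\ \hline
f=0&n(uQ-A)&-n\varepsilon A\\
f=1&(1-\varepsilon)\left[(n-2)A+2v^{m-1}\right]+2uQ-nA&2Q-n\varepsilon A
\end{array}$$
Inserting \eqref{weight}, with $u=w-1$ and $\varepsilon w=2$, now gives the stated expressions.

Next suppose that $v\leq\varepsilon$. Then $A_\ell=(1+\frac1m)A$ and $A_w=2A/w$, so that
$$\frac{\Gamma}{A}=-\Big(1+\frac1m\Big)|d\ell|^2+\frac1m\langle\vartheta,d\ell\rangle-\frac{|\vartheta|^2}{n-2}-\frac2m\langle\zeta,d\ell\rangle+(n-2)|\zeta|^2 .$$
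By \eqref{young} and the inequality $2|\zeta||d\ell|\leq|\zeta|^2+|d\ell|^2$, this is at most $n|\zeta|^2=nf(1-\varepsilon)x$. The claim thus follows from \eqref{sum}.

Finally, if $h=h_0$, then $v=1>\varepsilon$, both $d\ell$ and $\vartheta$ vanish, and \eqref{upper} is an equality. Nothing has then been discarded.
\end{proof}

The coefficients of $x$ and $y$ in $E_0$ and $E_1$ are all non-positive, so we may apply \eqref{amgm}. This gives
\begin{equation}\label{EF}
E_j\ \leq\ n\,v^mF_j(v),\qquad j=0,1,
\end{equation}
where, for $v\geq\varepsilon$,
\begin{align*}
F_0(v)&=(n-1)\left(w-v^{-1}\right)-m\,(v+1-\varepsilon)^{1/m}(2v-\varepsilon)^{1-1/m},\\
F_1(v)&=(n-1)\left(w-v-v^{-1}\right)+(m-1)\varepsilon,
\end{align*}
and, for $v\leq\varepsilon$,
$$F_j(v)=\frac{(n-1)v-mk_jv^2}{\varepsilon^2},\qquad k_0=\varepsilon^{1-1/m},\quad k_1=\varepsilon .$$
The two definitions of each $F_j$ agree at $v=\varepsilon$.

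\begin{lem}\label{second}
For any fixed $w$ satisfying \eqref{eps}, each of the functions $F_0$ and $F_1$ has a strict global maximum on $(0,\infty)$ at $v=1$.
\end{lem}

\begin{proof}
By \eqref{eps} and Bernoulli's inequality,
$$\varepsilon^{-3/2}\geq1+\frac{3}{2n}\geq\frac{n}{n-1}.$$
Hence $nk_j\varepsilon\leq n\varepsilon^{3/2}\leq n-1$, and both functions are increasing on $(0,\varepsilon]$. We may thus assume that $v\geq\varepsilon$.

The claim is then clear for $F_1$. For $F_0$, set $a_1=v+1-\varepsilon$ and $a_2=2v-\varepsilon$, so that $a_1-a_2=1-v$ and $a_1\geq v$. Since $m\,t^{1/m}\geq m+\log t\geq m+1-t^{-1}$ for all $t>0$,
$$m\,a_1^{1/m}a_2^{1-1/m}\ \geq\ ma_2+\frac{a_2}{a_1}(1-v)\ \geq\ ma_2+(1-v)-\frac{(1-v)^2}{v}.$$
It follows that $F_0(v)\leq F_0(1)-(n-2)(v-1)^2/v$.
\end{proof}

Now let
$$G=n\left[(1-f)F_0(1)+fF_1(1)\right].$$
The key point is that $G$ is a fixed function on $X$, independent of $h$. We have proved the following:

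\begin{prop}\label{defect}
For every Hermitian metric $h$ on $M$, the function
$$\mathscr{D}:=G\,v^m-A\,[s+n(n-1)]-\dv Y$$
is non-negative almost everywhere. It vanishes almost everywhere if and only if $\pi:(M,h)\to(X,h_0)$ is a biholomorphic isometry.
\end{prop}

\begin{proof}
Non-negativity follows from Lemma \ref{first}, inequality \eqref{EF}, and Lemma \ref{second}, and each of these steps is an equality for $h_0$.

Conversely, suppose that $\mathscr{D}=0$ almost everywhere. Then $v\equiv1$, by Lemma \ref{second} and continuity. When $v=1$, both $E_0$ and $E_1$ are strictly decreasing functions of $x+(m-1)y=\Lambda\omega_0$, so equality also forces $\Lambda\omega_0\equiv m$. The eigenvalues of $\omega_0$ relative to $\omega$ thus have product $1$ and sum $m$, and hence $\omega=\pi^*\omega_0$. This makes $\pi$ a proper local isometry of degree one, and so an isometry.
\end{proof}

\section{The Mass of Hermitian Metrics}\label{massive}

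Let $Y_0$ denote the $1$-form $Y$ associated with $h_0$. Since $v^md\mu_h=\pi^*d\mu_{h_0}$, and since $\pi$ has degree one, the equality case of Proposition \ref{defect} tells us that
$$\int_{M_R}G\,v^m\,d\mu_h=\int_{\{r\leq R\}}G\,d\mu_{h_0}=\int_{r=R}\star_{h_0}Y_0$$
for all large $R$. Applying the divergence theorem to the Lipschitz form $Y$, we therefore obtain
\begin{equation}\label{flux}
\int_{M_R}\Big(A\,[s+n(n-1)]+\mathscr{D}\Big)d\mu_h=\int_{r=R}\left(\star_{h_0}Y_0-\star_hY\right).
\end{equation}
No asymptotic condition has been used so far. It remains to recognize the right-hand side as a mass.

\begin{lem}\label{boundary}
If $h=h_0+e$ is Hermitian and asymptotic to $h_0$, then
$$\int_{r=R}\left(\star_{h_0}Y_0-\star_hY\right)=\int_{r=R}\star_{h_0}\mathbb{U}_{h_0}(e)+o(1)$$
as $R\to\infty$.
\end{lem}

\begin{proof}
For any $J$-invariant symmetric tensor $e$ on the end, let $\mathbb{Y}(e)$ be the derivative of the $(n-1)$-form $\star_hY$ at $h_0$ in the direction $e$. This is a first-order linear differential operator applied to $e$.

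Near $h_0$, only the first case of \eqref{weight} occurs, so $\mathscr{D}\,d\mu_h$ depends smoothly on the $2$-jet of $h$. It is non-negative and vanishes at $h_0$, so its derivative there is zero. Because $Gv^md\mu_h$ does not depend on $h$, this says that
$$u\,\dot s\,d\mu_{h_0}+d\,\mathbb{Y}(e)=0 .$$
On the other hand, the usual variation formula for the scalar curvature gives
$$u\,\dot s=\dv\mathbb{U}_{h_0}(e)+\langle\nabla du-(\Delta u)h_0-u\Ric,\ e\rangle .$$
Integrating these two equations with $e$ of compact support shows that the last term vanishes for every $J$-invariant $e$; of course, this also follows from the static equations. Hence $\mathbb{Y}(e)+\star_{h_0}\mathbb{U}_{h_0}(e)$ is closed for every such $e$. Multiplying $e$ by a cut-off function which equals $1$ near $\{r=R\}$ and $0$ near $\{r=2R\}$, we conclude that
$$\int_{r=R}\left[\mathbb{Y}(e)+\star_{h_0}\mathbb{U}_{h_0}(e)\right]=0 .$$

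It remains to estimate the non-linear terms. The forms $\theta$ and $d\ell$ are affine in $\nabla e$, with coefficients depending smoothly on $e$ and on the bounded tensors $J$ and $\nabla J$. Moreover, for $v$ near $1$, both $A$ and $Q\,du$ are $O(r)$, as are their $v$-derivatives. Thus
$$\left|\star_hY-\star_{h_0}Y_0-\mathbb{Y}(e)\right|\leq\mbox{const}\cdot r\,|e|\left(|e|+|\nabla e|\right)=o(r^{1-n})$$
by \eqref{decay}. Since $\{r=R\}$ has area $O(R^{n-1})$, the claim follows.
\end{proof}

Combining this with \eqref{relative} and \eqref{flux}, and using monotone convergence, we arrive at our main formula.

\begin{thm}\label{formula}
If $(M,h)$ satisfies the hypotheses of Theorem \ref{B}, then its mass exists in $\RR\cup\{+\infty\}$, and
$$\mass(h)=\mass(h_0)+c_{n,p}\int_M\Big(A\,[s+n(n-1)]+\mathscr{D}\Big)d\mu_h .$$
\end{thm}

Both terms of the integrand are non-negative, so Theorem \ref{B} follows from Proposition \ref{defect}. In light of Proposition \ref{surface}, this also proves Theorem \ref{A}.

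\section{Initial Data with $\mathbf{U}(2)$ Symmetry}

For the rest of the paper, $m=2$ and $p\geq3$. Any complete $\mathbf{U}(2)$-invariant metric on $X$ can be written as
\begin{equation}\label{bianchi}
h=dt^2+b^2\sigma^2+c^2g_{FS},\qquad t\in[0,\infty),
\end{equation}
where $t$ is the distance from the zero section. Smoothness means that $b$ and $c$ extend to smooth odd and even functions of $t$, respectively, with $b'(0)=p$ and $c(0)>0$. Set
$$\beta=\frac{b'}{b},\qquad\gamma=\frac{c'}{c},\qquad\tau=\frac bc,\qquad\varrho=(bc^2)^{1/3}.$$
The orbits then have mean curvature $H=\beta+2\gamma=3\varrho'/\varrho$ and scalar curvature
\begin{equation}\label{berger}
s_\Sigma=\frac{8-2\tau^2}{c^2}=\frac{\tau^{2/3}(8-2\tau^2)}{\varrho^2}\leq\frac{6}{\varrho^2}.
\end{equation}

Now let $K$ be a smooth invariant symmetric tensor on $X$. It necessarily takes the form
$$K=\kappa_0\,dt^2+2\kappa_1b\,dt\,\sigma+\kappa_2b^2\sigma^2+\kappa_3c^2g_{FS},$$
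and its trace $P=\kappa_2+2\kappa_3$ along the orbits is a smooth even function of $t$. The energy and momentum densities are
$$2\mu=s+12+(\tr K)^2-|K|^2,\qquad\mathcal{J}=\dv K-d\tr K,$$
and the dominant energy condition requires that $\mu\geq|\mathcal{J}|$. As in \cite{dh,dold}, the {\em renormalized Hawking mass} of an orbit is
$$\mathfrak{h}=\frac{\varrho^2}{2}\left(1+\varrho^2-\frac{\varrho^2}{9}W\right),\qquad\mbox{where}\quad W=H^2-P^2 .$$

\begin{defn}
The data $(h,K)$ are {\em asymptotically locally AdS, of mass $\mass\in\RR$,} if
$$\varrho\to\infty,\qquad\tau=1+o(\varrho^{-2}),\qquad\mathfrak{h}\to\mass$$
as $t\to\infty$.
\end{defn}

These requirements follow from the fall-off conditions imposed in \cite{dold}. For the soliton, $H=u(2+f)/(r\sqrt f)$, and $\mathfrak{h}\to-a^4/6=\mass(h_0)$.

Our first step is to eliminate $K$. The monotonicity of $\mathfrak h$ used below is taken from \cite{dh,dold}, while the change of radial variable is analogous to Bray and Khuri's solution \cite{bk} of the generalized Jang equation in spherical symmetry.

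\begin{lem}\label{jang}
Suppose that $(h,K)$ satisfies the hypotheses of Theorem \ref{C}, and has $\mass<0$. Then $H>|P|$ for all $t>0$, and
$$\tilde h=d\tilde t^{\,2}+b^2\sigma^2+c^2g_{FS},\qquad d\tilde t=\frac{H}{\sqrt W}\,dt,$$
is a smooth complete metric on $X$. Its orbits have mean curvature $\sqrt W$, and its scalar curvature is $-12+\mathscr{R}$, where
$$\mathscr{R}=2\Big(\mu-\frac PH\mathcal{J}(\partial_t)\Big)+\frac23\Big(\kappa_2-\kappa_3-\frac PH(\beta-\gamma)\Big)^2+2\kappa_1^2\ \geq0 .$$
\end{lem}

\begin{proof}
Set $\alpha=\beta-\gamma$ and $\kappa=\kappa_2-\kappa_3$. Then
\begin{align}
s&=s_\Sigma-2H'-\tfrac43H^2-\tfrac23\alpha^2,\label{riccati}\\
(\tr K)^2-|K|^2&=2\kappa_0P+\tfrac23P^2-\tfrac23\kappa^2-2\kappa_1^2,\nonumber\\
\mathcal{J}(\partial_t)&=\kappa_0H-\tfrac13HP-\tfrac23\alpha\kappa-P'.\label{momentum}
\end{align}
Solving for $H'$ and $P'$, we find, wherever $H\neq0$, that
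\begin{equation}\label{W}
\frac{W'}{H}=s_\Sigma+12-\frac43W-\frac23\,\frac{W}{H^2}\,\alpha^2-\mathscr{R}.
\end{equation}
Wherever $H>|P|$, the dominant energy condition gives $\mathscr{R}\geq0$, so \eqref{W} and \eqref{berger} imply that
$$\frac{d\mathfrak{h}}{d\varrho}=\varrho-\frac{\varrho^3}{6}s_\Sigma+\frac{\varrho^3}{6}\Big(\frac23\,\frac{W}{H^2}\,\alpha^2+\mathscr{R}\Big)\geq0 .$$

Now $W>9$ wherever $\mathfrak{h}<0$. Since $\mass<0$ and $\varrho\to\infty$, it follows that $H>|P|$ on some maximal interval $(t_0,\infty)$. On this interval $\mathfrak{h}\leq\mass<0$, and hence $W>9$. By continuity, this is only possible if $t_0=0$.

Near $t=0$, the ratio $P/H$ is a smooth odd function. Thus $H/\sqrt W$ is smooth and even, with value $1$ at $t=0$, and $\tilde h$ is smooth. It is complete because $d\tilde t\geq dt$. Finally, passing from $t$ to $\tilde t$ multiplies both $H$ and $\alpha$ by $\sqrt W/H$, and $2\,d\sqrt W/d\tilde t=W'/H$. Comparing \eqref{W} with formula \eqref{riccati} for $\tilde h$ therefore yields its scalar curvature.
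\end{proof}

Like every $\mathbf{U}(2)$-invariant metric on a spherical shell, $\tilde h$ is Hermitian; cf.\ \cite[Lemma 1]{leb}. To apply \eqref{flux}, we need to identify its complex structure with that of $X$, and then compute the boundary term.

\begin{prop}\label{invariant}
In the situation of Lemma \ref{jang}, an equivariant diffeomorphism makes $\tilde h$ into a Hermitian metric on the complex surface $X$. If $A$ and $\mathscr{D}$ are the associated functions, then
$$\int_X\left(A\,\mathscr{R}+\mathscr{D}\right)d\mu_{\tilde h}=\frac{12\pi^2}{p}\left[\mass-\mass(h_0)\right].$$
\end{prop}

\begin{proof}
Since $d\varrho/d\tilde t=(1+\varrho^2-2\mathfrak{h}\varrho^{-2})^{1/2}$ and $b=\varrho\,(1+o(\varrho^{-2}))$, we may set
$$\rho=-\int_{\tilde t}^\infty\frac{d\tilde t}{b}=-\sinh^{-1}(1/\varrho)+o(\varrho^{-3}).$$
Near the zero section, $e^{p\rho}$ is $\tilde t$ times a smooth, positive, even function. Declaring that $\rho=\log|z|$ thus defines a diffeomorphism onto $X$, under which $\tilde h$ becomes the Hermitian metric $b^2(d\rho^2+\sigma^2)+c^2g_{FS}$.

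Because we also have $\rho=-\sinh^{-1}(1/r)+O(r^{-5})$, it follows that $\varrho=r\,(1+o(r^{-2}))$. Setting $b=r\xi$ and $c=r\eta$, we therefore have
\begin{equation}\label{expand}
\xi,\eta=1+o(r^{-2}),\qquad\sqrt W=\frac{3u}{r}-\frac{3\mass}{r^4}+o(r^{-4}).
\end{equation}
Now $v=\sqrt f/(\xi\eta)$, and, with dots denoting $\tilde t$-derivatives,
$$\theta=\Big(\frac{2\dot c}{c}-\frac{2b}{c^2}\Big)d\tilde t,\qquad\dot\ell=\frac{4u}{b}-\frac{2\dot b}{b}-\frac{2\dot c}{c},\qquad\dot u=\frac{r^2f}{b}.$$
The flux of $Y$ through an orbit is consequently $2\pi^2/p$ times
$$\Phi=A\left(2\sqrt W\,bc^2-2b^2-4uc^2\right)+Q\,r^2fc^2,$$
where $A=wv^2-v$ and $Q=v^2-2v/w$ for large $r$.

Let $\Psi(r,\xi,\eta)$ be the result of replacing $\sqrt W$ by $3u/r$ in this expression. By \eqref{expand}, $\Phi=\Psi-6\mass+o(1)$. Expanding in $r$, we find that
$$\Psi=r^4\,\frac{6\xi-3}{\xi^2}+r^3\left[\frac{(1-\xi\eta)(6\xi-4)}{\xi^2}-\frac{2}{\eta^2}-\frac{2\eta}{\xi}\right]+O(r^2),$$
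where the $(\xi,\eta)$-derivatives of the remainder are also $O(r^2)$. The coefficients of $r^4$ and $r^3$ both have a critical point at $(\xi,\eta)=(1,1)$, so \eqref{expand} implies that
$$\Phi=\Psi(r,1,1)-6\mass+o(1).$$
The same formula holds for $h_0$, with $\mass(h_0)$ in place of $\mass$. The result now follows from \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $\mass<0$. Propositions \ref{defect} and \ref{invariant} then show that $\mass\geq\mass(h_0)$.

If equality holds, they also show that $\tilde h=h_0$ and $\mathscr{R}=0$. Since $|P|<H$, the latter means that $\mu=0$, $\mathcal{J}=0$, $\kappa_1=0$, and
$$(\kappa_2,\kappa_3)=(\beta,\gamma)\tanh\chi,\qquad\mbox{where}\quad\tanh\chi:=P/H .$$
Notice that $d\tilde t=\cosh\chi\,dt$, and that $\chi$ is a smooth odd function of $t$. The equation $u\,dT/dt=\sinh\chi$ therefore defines a smooth invariant graph in the space-time $-u^2dT^2+h_0$, and the induced metric on this graph is $h$. Its unit normal is $u^{-1}\cosh\chi\,\partial_T+\sinh\chi\,\partial_{\tilde t}$, so its second fundamental form has the same components $\kappa_1$, $\kappa_2$, $\kappa_3$ as $K$. Both tensors satisfy $\mathcal{J}=0$, and $H>0$, so \eqref{momentum} shows that they also have the same $\kappa_0$.

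Conversely, on any invariant space-like hypersurface of the soliton space-time, $\varrho^2W/9$ is the squared space-time norm of $d\varrho$. Thus $\mathfrak{h}$ is the same function of $\varrho$ as it is on a static slice, and $\mass=\mass(h_0)$.
\end{proof}

\section{The Static Equations Revisited}

Static metrics are critical points of the mass. Theorem \ref{C} identifies the minimum, but does not exclude other critical points. We will now do this by examining the static equations directly.

Let $h$ be given by \eqref{bianchi}, let $N(t)$ be smooth, even, and positive, and set $\nu=N'/N$. The assumption that $-N^2dT^2+h$ is asymptotically locally AdS will only be used through the conditions
\begin{equation}\label{limits}
\tau\to1,\qquad\nu\to1,\qquad\gamma\to1\qquad\mbox{as }t\to\infty .
\end{equation}
The first of these says that conformal infinity is round; static metrics with squashed conformal infinity are studied in \cite{cswmk}.

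With $\mathscr{V}=Nbc^2$, the Einstein equations read
\begin{equation}\label{einstein}
\frac{(\mathscr{V}\nu)'}{\mathscr{V}}=4,\qquad\frac{(\mathscr{V}\beta)'}{\mathscr{V}}=4+\frac{2\tau^2}{c^2},\qquad\frac{(\mathscr{V}\gamma)'}{\mathscr{V}}=4+\frac{4-2\tau^2}{c^2},
\end{equation}
together with the constraint
\begin{equation}\label{constraint}
\nu\beta+2\nu\gamma+2\beta\gamma+\gamma^2=6+\frac{4-\tau^2}{c^2}.
\end{equation}

\begin{lem}\label{signs}
For all $t>0$, we have $\tau\leq1$ and $\gamma>\nu>0$.
\end{lem}

\begin{proof}
By \eqref{einstein}, $[\mathscr{V}(\log\tau)']'=4\mathscr{V}(\tau^2-1)/c^2$, so $\tau$ cannot have a local maximum greater than $1$. Since $\tau(0)=0$ and $\tau\to1$, it follows that $\tau\leq1$. The functions $\mathscr{V}\nu$ and $\mathscr{V}(\gamma-\nu)$ therefore have positive derivatives, and both vanish at $t=0$.
\end{proof}

We now introduce two quantities that vanish identically for the soliton:
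$$U=1-\frac{\nu\gamma}{\tau^2},\qquad Z=\nu\left(1+c^{-2}\right)-\gamma .$$

\begin{lem}\label{system}
These satisfy the homogeneous linear system
$$(\mathscr{V}Z)'=\frac{2\mathscr{V}\tau^2}{c^2}\,U,\qquad U'=\frac{8\gamma-4\nu+2\nu^2\gamma}{(\nu+2\gamma)\,\tau^2}\,Z+\frac{2\nu^2}{(\nu+2\gamma)\,c^2}\,U,$$
all of whose coefficients are positive for $t>0$.
\end{lem}

\begin{proof}
The first equation is immediate from \eqref{einstein}. Next, set $S=\nu(\beta+\gamma)-2$. Multiplying \eqref{constraint} by $\nu$ and rearranging, we obtain
\begin{equation}\label{S}
(\nu+2\gamma)\,S=(4-\nu\gamma)\,Z-\frac{\nu\tau^2}{c^2}\,U .
\end{equation}
On the other hand, \eqref{einstein} gives
\begin{align*}
\tau^2U'&=2\nu\gamma\,(\nu+2\beta+\gamma)-4\gamma-4\nu\left(1+c^{-2}\right)+\frac{2\nu\tau^2}{c^2}\\
&=(2\nu\gamma-4)\,Z+4\gamma S+\frac{2\nu\tau^2}{c^2}\,U .
\end{align*}
Eliminating $S$ by \eqref{S} yields the second equation. The coefficients are positive by Lemma \ref{signs}.
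\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Since $\nu$, $\gamma$, and $\tau$ are smooth odd functions, with $\tau'(0)\neq0$, the function $U$ extends smoothly to $t=0$. Moreover, $\mathscr{V}Z$ vanishes there.

If $U(0)>0$, Lemma \ref{system} shows that $Z>0$ and $U'>0$ for as long as $U$ remains positive. Hence $U\geq U(0)$ for all $t$. But $U\to0$ by \eqref{limits}, so this is impossible. The same argument applied to $(-U,-Z)$ rules out $U(0)<0$.

Thus $U(0)=0$. Near $t=0$, both $\mathscr{V}$ and $\tau$ are comparable to $t$, so the first equation of Lemma \ref{system} gives $|Z(t)|\leq\mbox{const}\cdot t^3\sup_{[0,t]}|U|$. The coefficients of $Z$ and $U$ in the second equation are $O(t^{-2})$ and $O(t)$, and hence
$$|U'(t)|\leq\mbox{const}\cdot t\,\sup\nolimits_{[0,t]}|U| .$$
It follows that $U$ and $Z$ vanish near $t=0$, and therefore everywhere, by uniqueness for linear systems. By \eqref{S}, $S$ also vanishes.

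The equations $U=Z=0$ say that
$$c'=\tau\sqrt{1+c^2},\qquad N=\mbox{const}\cdot\sqrt{1+c^2},$$
and $S=0$ then says that $(\tau^2c^4)'=(c^4)'$. Hence $\tau^2=1-c(0)^4/c^4$. The smoothness condition $b'(0)=p$ now becomes $2\sqrt{1+c(0)^2}=p$, so that $c(0)=a$. Taking $r=c$ as our radial coordinate, we recover \eqref{soliton}.
\end{proof}

\end{document}
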